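\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Wh}{\mathcal W}
\newcommand{\Xh}{\mathcal X}
\newcommand{\Yh}{\mathcal Y}
\newcommand{\Zh}{\mathcal Z}
\newcommand{\ea}{\mathfrak a}
\newcommand{\ep}{\mathfrak p}
\newcommand{\emm}{\mathfrak m}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\RRe}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
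\newtheorem{cor}[theorem]{Corollary}
\begin{document}
\title{Hyperbolic solenoids of prime degree\\ and curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a smooth curve $C$ over a finite field, complete or not, the ``explicit formula'' of analytic number theory has a simple shape. Let $\alpha$ be a test function supported on the positive real axis and put $\Phi(s)=\int_\R e^{ts}\alpha(t)\,dt$. Then
\begin{equation}\label{eq:explicit}
\sum_{\rho\ \mathrm{pole}}\Phi(\rho)-\sum_{\rho\ \mathrm{zero}}\Phi(\rho)
=\sum_x\log Nx\sum_{k\ge1}\alpha(k\log Nx).
\end{equation}
Here $x$ runs over the closed points of $C$, and the poles and zeroes are those of $\zeta_C(s)=\prod_x(1-Nx^{-s})^{-1}$.

Deninger has proposed that such formulas are trace formulas for flows on three-dimensional spaces foliated by Riemann surfaces, with the primes as closed orbits \cite{D1}. In \cite{D2} he found the space belonging to an elliptic curve. It is the suspension of the solenoid obtained by iterating a lift of Frobenius to a complex torus. Filali and Lemma extended this to ordinary abelian varieties \cite{FL}. Leichtnam formulated axioms for curves of higher genus and left the existence of examples open \cite{L}.

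In all this work one starts from arithmetic and looks for dynamics. One may also ask whether the dynamical structure by itself forces the closed orbits to be the primes of a global field. We prove that it does for a natural class of systems with hyperbolic leaves.

Let $M$ be an inverse limit of unramified coverings of compact Riemann surfaces of genus at least two. Let $\varphi$ be a homeomorphism of $M$ which is holomorphic along the leaves and expansive across them. Our main result, theorem \ref{main}, says in particular:

\medskip
\noindent{\it If the topological entropy of $\varphi$ is $\log p$ for a prime number $p$, then there are two smooth geometrically irreducible curves $C^+$ and $C^-$ over $\F_p$ whose closed points are in bijection with the closed orbits of the suspension of $\varphi$, in such a way that $l(\gamma_x)=\log Nx$.}

\medskip
Thus the dynamical zeta function is $\zeta_{C^+}(s)\zeta_{C^-}(s)$. It satisfies the Riemann hypothesis, and the Lefschetz formula of the system is the explicit formula \eqref{eq:explicit} for $C^+\amalg C^-$. Monodromy along closed orbits becomes Frobenius conjugacy. One consequence can be stated without solenoids: if an unramified self-correspondence of a compact Riemann surface of genus at least two has prime degree $p$ and connected iterates, then its eigenvalues on $H^1$ are zero, roots of unity, or of absolute value $\sqrt p$.

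For arbitrary entropy $\log d$ we attach to $\varphi$ an ideal $\ea$ of a totally real field and show that $N\ea$ divides $d$. The main theorem holds, over $\F_d$, whenever $\ea$ is a prime power of norm $d$. This case occurs for every finite field, with curves of arbitrarily large genus.

The closest earlier work is Ihara's \cite{I1}, \cite{I2}. To a torsion-free irreducible cocompact lattice in $\PSL_2(\R)\times\PSL_2(F_\ep)$ he attaches a curve over the field with $N\ep^2$ elements, and he describes its non-special points by conjugacy classes in the lattice. The examples in our last section are a dynamical form of his construction. The new point is the converse, where neither a lattice in a product nor a $p$-adic structure is given in advance. Its first step is Margulis' commensurator theorem, applied to correspondences as in \cite{Mo} and to solenoids as in \cite{BN}. This only exhibits our system as a covering of a system of Shimura curves, and the covering need not be defined by congruence conditions. We show that compatibility with the dynamics forces it to have good reduction over the ordinary locus, by a variant of Dwork's trick (cf.\ \cite{K}). No case of the congruence subgroup problem is used.

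The Riemann hypothesis for our systems is deduced from Weil's theorem; we do not obtain an analytic proof of it. Our flows are isometric along the leaves, so they do not satisfy the conformality condition of \cite{D2} and \cite{L}. Nothing is claimed about number fields.

Section 2 contains the background on solenoids. In section 3 we state the results and construct the ideal. Section 4 gives the criterion for good reduction, and section 5 the proof of the main theorem. The examples are in section 6.

\section{Hyperbolic solenoids and correspondences}

By a \emph{surface} we mean a compact Riemann surface whose components have genus at least two, with its hyperbolic metric. Coverings of surfaces are finite, unramified and holomorphic. The upper half plane is denoted by $\HH$.

A \emph{hyperbolic solenoid} is the inverse limit $M$ of a sequence of coverings $X_0\leftarrow X_1\leftarrow\cdots$ of connected surfaces, of unbounded degree over $X_0$. Let $p_\nu:M\to X_\nu$ be the projections. The path components of $M$ are called leaves. They are complete hyperbolic Riemann surfaces. An \emph{automorphism} of $M$ is a homeomorphism $\varphi$ which is holomorphic on the leaves; it then maps leaves isometrically onto leaves. We call $\varphi$ \emph{transversally expansive} if, for some $\nu$, a point $x$ is determined by the sequence $(p_\nu\varphi^ix)_{i\in\Z}$. The solenoid of \cite{D2} has the corresponding property with tori in place of surfaces.

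\begin{lemma}\label{factor}
A continuous map $\psi$ from $M$ to a surface $X'$ which is a holomorphic local isometry on every leaf factors through some $X_\nu$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be smaller than the injectivity radius of $X'$. By compactness there is a $\nu$ such that $p_\nu x=p_\nu y$ implies $\dist(\psi x,\psi y)<\varepsilon$. Given such $x$ and $y$, choose pointed universal coverings $i_x,i_y$ of their leaves by $\HH$ with $p_\nu i_x=p_\nu i_y$. Then $\psi i_x$ and $\psi i_y$ are everywhere $\varepsilon$-close. They therefore lift to two elements of $\PSL_2(\R)$ which are at bounded distance as maps of $\HH$. Such elements are equal, so $\psi x=\psi y$.
\end{proof}

In particular we may view $M$ as a limit of algebraic curves, and $\varphi$ as an algebraic automorphism of this limit.

A \emph{correspondence} is a pair of coverings $\sigma,\tau:Z\to X$. We put $Z_0=X$ and
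\[
Z_n=\{(z_1,\dots,z_n)\in Z^n\mid \tau z_i=\sigma z_{i+1}\},
\]
with the maps $\sigma_n(z)=\sigma z_1$ and $\tau_n(z)=\tau z_n$ to $X$. The \emph{path space} consists of the two-sided sequences $(z_i)$ with $\tau z_i=\sigma z_{i+1}$. It carries the shift. We call the correspondence \emph{irreducible} if all $Z_n$ are connected. Then $\sigma$ and $\tau$ have the same degree $d$ by Hurwitz's formula. If $d\ge2$, the shift is a transversally expansive automorphism of a hyperbolic solenoid.

The converse also holds. The stabilization of degrees in its proof is familiar from Willis' theory of tidy subgroups \cite{W}.

\begin{prop}\label{present}
Every transversally expansive automorphism $\varphi$ of a hyperbolic solenoid is isomorphic to the shift of an irreducible correspondence of some degree $d\ge2$. Its topological entropy is $\log d$.
\end{prop}

\begin{proof}
Take $\nu$ as in the definition of expansiveness. For a finite interval $I\subset\Z$ let $X(I)$ be the normalization of the image of $(p_\nu\varphi^i)_{i\in I}:M\to X_\nu^I$. By lemma \ref{factor} this is a connected surface covering $X_\nu$. We have $M=\varprojlim X(I)$, and $\varphi$ identifies $X(I+1)$ with $X(I)$.

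The surface $X([0,n+1])$ is a component of
\[
X([0,n])\times_{X([1,n])}X([1,n+1]).
\]
Hence its degree over $X([0,n])$ is a non-increasing function of $n$. Let it be equal to $d$ for $n\ge m$, and put $X=X([0,m])$ and $Z=X([0,m+1])$. Then $X([0,m+n])$ is a component of $Z_n$. Both have degree $d^n$ over $X$, so they coincide. Thus $M$ is the path space, and $d\ge2$ because $M$ is not a surface.

The uniform structure of $M$ is defined by the pseudo-metrics $\delta_k$ pulled back along $(z_i)\mapsto(z_{-k},\dots,z_k)\in Z_{2k+1}$. Let $\varepsilon$ be smaller than the injectivity radius of $X$. We have $\delta_k(\varphi^ix,\varphi^iy)<\varepsilon$ for $0\le i\le n$ if and only if the images of $x$ and $y$ in $Z_{2k+1+n}$ are at distance less than $\varepsilon$. Indeed the short connecting geodesics are unique and hence agree on overlaps. For fixed $k$ and $\varepsilon$, the maximal size of an $\varepsilon$-separated subset of $Z_{2k+1+n}$ is comparable to the area of this surface, hence to $d^n$.
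\end{proof}

We call $d$ the \emph{degree} of $\varphi$. The suspension of $\varphi$ with return time $\log d$ is a flow on a compact three-dimensional space foliated by Riemann surfaces. Its closed orbits $\gamma$ correspond to the finite orbits of $\varphi$, and an orbit with $n$ elements has length $l(\gamma)=n\log d$. We set
\[
\zeta_\varphi(s)=\prod_\gamma(1-e^{-sl(\gamma)})^{-1}.
\]

Fix a correspondence as in proposition \ref{present}. Write $X=\Gamma\backslash\HH$ and $Z=\Delta\backslash\HH$, so that $\sigma$ is induced by the identity and $\tau$ by some $g\in\PSL_2(\R)$. Thus $\Delta\subset\Gamma\cap g^{-1}\Gamma g$. Put $\Delta_0=\Gamma$ and $\Delta_n=\bigcap_{0\le i<n}g^{-i}\Delta g^i$. Since $Z_n$ is connected, the map $z\mapsto(z,gz,\dots,g^{n-1}z)$ identifies it with $\Delta_n\backslash\HH$. We have
\begin{equation}\label{eq:tidy}
[\Gamma:\Delta_n]=d^n,\qquad(\Gamma g\Gamma)^n=\Gamma g^n\Gamma .
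\end{equation}
For the second equation take $\gamma_i\in\Gamma$. Then $z\mapsto(z,\gamma_1gz,\gamma_2g\gamma_1gz,\dots)$ is another universal covering of $Z_n$ over $X$, so it differs from the first one by an element of $\Gamma$. Applying $\tau_n$ gives $g\gamma_{n-1}g\cdots\gamma_1g\in\Gamma g^n\Gamma$.

The group $\Lambda=\langle\Gamma,g\rangle$ commensurates $\Gamma$ and is not discrete. Otherwise $\Delta$ would contain a normal subgroup of finite index in $\Lambda$. This subgroup would lie in every $\Delta_n$, contrary to \eqref{eq:tidy}.

A point $x\in\Fix(\varphi^n)$ is the same as a point of $Z_n$ where $\sigma_n=\tau_n$. It is represented by a point $z\in\HH$ fixed by some $h\in\Gamma g^n$. Its \emph{multiplier}, the derivative of $\varphi^n$ along the leaf at $x$, is $\lambda=h'(z)$.

\begin{prop}\label{lefschetz}
Let $U=\sigma_*\tau^*$ act on $H^\bullet(X,\C)$. Then $U=d$ on $H^0$ and $H^2$, the eigenvalues of $U$ on $H^1$ have absolute value less than $d$, and for $n\ge1$
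\begin{equation}\label{eq:lef}
\#\Fix(\varphi^n)=2d^n-\Tr(U^n\mid H^1(X,\C)).
\end{equation}
\end{prop}

\begin{proof}
The assertion on $H^0$ and $H^2$ is clear. A multiplier equal to $1$ would give $\sigma_n=\tau_n$ on all of $Z_n$. Then $Z_{2n}$ would contain the diagonal of $Z_n\times_XZ_n$ as a proper component, which is impossible. So $Z_n$ meets the diagonal of $X\times X$ transversally, and \eqref{eq:lef} is the Lefschetz formula for $U^n=\sigma_{n*}\tau_n^*$.

The operator $U$ respects the Hodge decomposition. Let $\omega$ be a holomorphic or antiholomorphic eigenform of norm one. Its eigenvalue is the scalar product of $\tau^*\omega$ and $\sigma^*\omega$, and both forms have norm $\sqrt d$. If the eigenvalue had absolute value $d$, they would be proportional. The zeroes of $\omega$ would then lift to a non-empty discrete $\Lambda$-invariant subset of $\HH$, and $\Lambda$ would be discrete.
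\end{proof}

\section{The arithmetic of the closed orbits}

Throughout, $\varphi$ is a transversally expansive automorphism of degree $d$ of a hyperbolic solenoid $M$.

Since $\Lambda$ is not discrete, $\Gamma$ has infinite index in its commensurator. By Margulis' theorem \cite[Ch.~IX]{Ma} it is arithmetic. Explicitly \cite[Ch.~8]{MR}, there are a totally real field $F\subset\R$ and a quaternion division algebra $B$ over $F$, split at the given real place and at no other, with the following properties. The group $\Gamma$ is commensurable with the image of the norm one group of an order in $B$. Its commensurator is $B_+^\times/F^\times$, where the subscript denotes positive reduced norm. In particular $\Lambda\subset B_+^\times/F^\times$.

\begin{theorem}\label{ideal}
There is an integral ideal $\ea\ne(1)$ of $F$ such that:
\begin{itemize}
\item[a)] if $\lambda$ is the multiplier of a fixed point of $\varphi^n$, then $\lambda+\lambda^{-1}$ lies in $F$ and has denominator $\ea^n$;
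\item[b)] the norm $N\ea$ divides $d$.
\end{itemize}
\end{theorem}

If $d$ is prime, it follows that $\ea$ is a prime ideal of norm $d$.

To formulate the main result we need one more notion. A \emph{Galois covering} of $(M,\varphi)$ with group $G$ is a connected $G$-covering $M'\to M$, pulled back from one of the surfaces $X_\nu$, together with a lift $\varphi'$ of $\varphi$ commuting with $G$. Every closed orbit then has a monodromy class in $G$: if $x$ has exact period $n$ and $x'$ lies over $x$, it is the class of the element $c$ with $\varphi'^nx'=cx'$.

\begin{theorem}\label{main}
Assume that $d$ is prime, or more generally that $\ea$ is a power of a prime ideal and $N\ea=d$. Then there are smooth, geometrically irreducible affine curves $C^+$ and $C^-$ over $\F_d$ with the following properties.
\begin{itemize}
\item[a)] There is a bijection
\[
\Per(\varphi)\longrightarrow C^+(\overline\F_d)\amalg C^-(\overline\F_d)
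\]
from the set of periodic points, under which $\varphi$ becomes Frobenius on $C^+$ and its inverse on $C^-$. Hence the closed orbits correspond to the closed points $x$ of $C^+\amalg C^-$, and $l(\gamma_x)=\log Nx$.
\item[b)] The non-zero eigenvalues of $U$ on $H^1(X,\C)$ are, with multiplicities, the eigenvalues of Frobenius on $H^1_c$ of $(C^+\amalg C^-)\otimes\overline\F_d$.
\item[c)] Every Galois covering of $(M,\varphi)$ with group $G$ gives \'etale $G$-coverings of $C^+$ and $C^-$. The monodromy class of $\gamma_x$ is the Frobenius class of $x$ for $x\in C^+$, and its inverse for $x\in C^-$.
\end{itemize}
\end{theorem}

Together with proposition \ref{lefschetz} and Weil's theorem for curves, this has the following consequences.

\begin{cor}\label{rh}
Under the assumptions of theorem \ref{main} we have
\[
\zeta_\varphi(s)=\zeta_{C^+}(s)\,\zeta_{C^-}(s)=\frac{\det(1-d^{-s}U\mid H^1(X,\C))}{(1-d^{1-s})^2}.
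\]
All zeroes lie on $\RRe s=1/2$, apart from trivial zeroes on $\RRe s=0$ which come from the points at infinity of $C^\pm$. The explicit formula \eqref{eq:explicit} for $C^+\amalg C^-$ agrees term by term with the trace formula
\[
\sum_{j=0}^2(-1)^j\sum_{d^\rho\in\operatorname{Spec}(U\mid H^j)}\Phi(\rho)=\sum_\gamma l(\gamma)\sum_{k\ge1}\alpha(kl(\gamma)),
\]
which is obtained from \eqref{eq:lef} by Poisson summation.
\end{cor}

\begin{cor}
Let $\sigma,\tau:Z\to X$ be an irreducible correspondence of prime degree $p$. Every eigenvalue of $\sigma_*\tau^*$ on $H^1(X,\C)$ is zero, a root of unity, or an algebraic integer all of whose conjugates have absolute value $\sqrt p$.
\end{cor}

\begin{proof}[Proof of theorem \ref{ideal}]
For a prime $\ep$ of $F$ and $h\in B^\times/F^\times$ put
\[
\ell_\ep(h)=\max\bigl(0,-v_\ep(\trd(h)^2/\nrd(h))\bigr).
\]
If $B$ is ramified at $\ep$, this is zero and $B_\ep^\times/F_\ep^\times$ is compact. Otherwise it is the translation length of $h$ on the tree of $\mathrm{PGL}_2(F_\ep)$. Define $\ea=\prod\ep^{\ell_\ep(g)}$.

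The group $\Gamma$ has bounded orbits on each tree. For $h\in\Gamma g^n$ we have $h^m\in\Gamma g^{nm}\Gamma$ by \eqref{eq:tidy}. Letting $m$ grow gives $\ell_\ep(h)=n\ell_\ep(g)$. If $h$ fixes a point of $\HH$ with derivative $\lambda$, then
\[
\lambda+2+\lambda^{-1}=\trd(h)^2/\nrd(h).
\]
This proves a).

For b) we need two facts, which will be used again in section 5. Let $S$ be the set of primes dividing $\ea$.

\smallskip
(i) {\it The image of $\Lambda$ in the restricted product of the groups $B_\ep^\times/F_\ep^\times$, $\ep\notin S$, lies in a compact open subgroup $\overline K$.}

Both $\Gamma$ and the powers of $g$ are relatively compact in this product. By \eqref{eq:tidy} so is the semigroup $\bigcup_{n\ge0}\Gamma g^n\Gamma$. Its closure is a compact subsemigroup of a topological group, hence a group. Finally, every compact subgroup of a totally disconnected locally compact group lies in a compact open one.

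\smallskip
(ii) {\it For $\ep\in S$, the group $\Gamma$ fixes a vertex $x_\ep$ on the axis of $g$.}

Put $\ell=\ell_\ep(g)>0$. Among the points of the metric tree fixed by $\Gamma$, let $x$ be closest to the axis, at distance $r$. By \eqref{eq:tidy} we have for all $\gamma\in\Gamma$
\begin{equation}\label{eq:tree}
\dist(g^{-1}x,\gamma gx)=\dist(x,g^2x)=2r+2\ell .
\end{equation}
Suppose $r>0$. The geodesics from $x$ to $gx$ and to $g^{-1}x$ have length $2r+\ell$, and both leave $x$ in the direction of the axis. By the choice of $x$, some $\gamma\in\Gamma$ moves this direction. For this $\gamma$ the left side of \eqref{eq:tree} is $4r+2\ell$, a contradiction. So $x$ lies on the axis. If $x$ is interior to an edge, then \eqref{eq:tree} shows that no element of $\Gamma$ inverts this edge, and we may replace $x$ by an endpoint.

\smallskip
Now let $\Gamma'_n$ be the group of those elements of $B_+^\times/F^\times$ which lie in $\overline K$ and fix $x_\ep$ and $g^{-n}x_\ep$ for all $\ep\in S$. It is a discrete subgroup of $\PSL_2(\R)$ containing $\Delta_n$. If $S$ were empty, then $\Lambda\subset\Gamma_0'$ would be discrete. Hence $\ea\neq(1)$.

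By strong approximation for the norm one group of $B$, the group $\Gamma'_0$ acts transitively on the product of the spheres of radius $n\ell_\ep(g)$ about the $x_\ep$. Thus for $n\ge1$
\[
[\Gamma'_0:\Gamma'_n]=N\ea^n\prod_{\ep\in S}(1+N\ep^{-1}).
\]
This number divides $[\Gamma'_0:\Delta_n]=[\Gamma_0':\Gamma]\,d^n$ for every $n$. Therefore $N\ea$ divides $d$.
\end{proof}

\section{Good reduction of coverings of a Frobenius lift}

In this section $L$ is a finite extension of $\Q_p$, with integers $\Oh_L$, maximal ideal $\emm$ and residue field $k$. We write $\overline\Oh$ for the integers of $\overline L$, and $d>1$ is a power of $p$.

A \emph{Frobenius correspondence of degree $d$} is a pair of morphisms $\sigma,\tau:\Zh\to\Xh$ of smooth separated curves of finite type over $\Oh_L$ such that:
\begin{itemize}
\item $\sigma$ is \'etale and induces an isomorphism of the special fibres;
\item the special fibre $\Xh_k$ is affine, and its endomorphism $f=\tau\sigma^{-1}$ is a finite universal homeomorphism of constant degree $d$.
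\end{itemize}
We define $\Zh_n$, $\sigma_n$, $\tau_n$ and paths as before.

\begin{prop}\label{periodic}
The curve $\Xh_{\overline k}$ has a model $C$ over $\F_d$ whose Frobenius endomorphism is $f$. Reduction gives a bijection from the set of periodic paths with values in $\overline\Oh$ onto $C(\overline\F_d)$, and it takes the shift to $f$. Automorphisms of the correspondence act on $C$ over $\F_d$.
\end{prop}

\begin{proof}
Let $P$ be the coordinate ring of $\Xh_{\overline k}$. Since the curve is smooth, $f^*$ maps $P$ isomorphically onto the subring of $d$-th powers. Thus $\kappa(x)=(f^*)^{-1}(x^d)$ is an automorphism of $P$ which raises constants to the $d$-th power. It preserves the coordinate ring of $\Xh_k$. On that ring it has finite order, because a smooth curve over a finite field has only finitely many automorphisms. So $\kappa$ is a continuous descent datum from $\overline k$ to $\F_d$. On the fixed ring we have $f^*x=x^d$. This gives $C$. Automorphisms commuting with $f$ commute with $\kappa$, so they descend.

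The paths of period dividing $n$ are the points of the closed subscheme $\sigma_n=\tau_n$ of $\Zh_n$. The map $\sigma_n$ is \'etale, and the differential of $\tau_n$ vanishes on the special fibre. Hence this subscheme is \'etale over $\Oh_L$ along its special fibre, which is $\Fix(f^n)$. Hensel's lemma gives the bijection.
\end{proof}

\begin{prop}\label{dwork}
Let $W\to\Xh_L$ be finite \'etale, and let an isomorphism $\sigma^*W\cong\tau^*W$ over $\Zh_L$ be given. After a finite extension of $L$, the covering $W$ extends to a finite \'etale covering $\Wh\to\Xh$, and the two resulting maps $\sigma^*\Wh\to\Wh$ form a Frobenius correspondence of degree $d$.
\end{prop}

\begin{proof}
Let $\Wh$ be the normalization of $\Xh$ in $W$. Choose a point $b$ on a given component of $\Xh_{\overline k}$, and enlarge $L$ so that $b$ is rational. Since $f$ permutes the finite set $\Xh(k)$, we have $f^nb=b$ for some $n\geq1$.

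Let $R=\Oh_L[[u]]$ be the completed local ring of $\Xh$ at $b$. Then $\tau_n\sigma_n^{-1}$ defines an endomorphism of $R$. It is given by a power series $\Psi(u)$ with $\Psi(0)\in\emm$ and $\Psi'\equiv0\bmod\emm$. By Hensel's lemma $\Psi$ has a fixed point, which we move to $u=0$. Then
\begin{equation}\label{eq:contract}
|\Psi(u)|\le|u|\max(|\emm|,|u|)\qquad\text{for }|u|<1,
\end{equation}
where $|\emm|<1$ is the absolute value of a uniformizer.

The covering $W$ gives a finite \'etale algebra $E$ over $R[1/p]$, of rank $m$ say. By assumption $E\cong\Psi^*E$. Enlarge $L$ so that the fibre of $E$ at $u=0$ splits. The ring of convergent power series over $L$ is henselian. Hence there are exactly $m$ homomorphisms of $R[1/p]$-algebras $\beta_1,\dots,\beta_m$ from $E$ to this ring. As $E$ is a finite module, all the series $\beta_i(e)$ converge on a common disc about $0$.

The $m$ homomorphisms from $\Psi^*E$ are $r\otimes e\mapsto r\cdot(\beta_i(e)\circ\Psi)$. Because $E\cong\Psi^*E$, every series $\beta_i(e)$ is therefore an $R[1/p]$-linear combination of series $\beta_{i'}(e')\circ\Psi$. Applying this repeatedly and using \eqref{eq:contract}, we see that all $\beta_i(e)$ converge on the whole open unit disc.

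If $e$ is integral over $R$, then $\beta_i(e)$ is bounded by $1$ on this disc, so it lies in $R$. Hence the $\beta_i$ take values in $R[1/p]$, and $E\cong R[1/p]^m$. Normalization commutes with completion for our excellent schemes. It follows that $\Wh$ is \'etale over $b$, and thus over the generic point of the chosen component. This remains true after any further extension of $L$.

We do this for every component. Then $\Wh\to\Xh$ is \'etale in codimension one, hence \'etale by the Zariski--Nagata purity theorem. Since $\Zh$ is normal, the given isomorphism extends to $\sigma^*\Wh\cong\tau^*\Wh$. The two maps to $\Wh$ are base changes of $\sigma$ and $\tau$, so they have the required properties.
\end{proof}

The covering $\Wh$ is a normalization. Hence a finite group acting compatibly on $\Zh$, $\Xh$ and $W$ also acts on $\Wh$.

\section{Reduction of the solenoid modulo $p$}

We now assume that $\ea=\ep^\ell$ and $d=q^\ell$, where $q=N\ep$. Let $\Oh$ be the ring of integers of $F_\ep$ and $\varpi$ a uniformizer. Put $a=\operatorname{diag}(\varpi,1)$, and let $T$ be the group of diagonal matrices in $\GL_2(\Oh)$.

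Lift $g$ to $B^\times$. By fact (ii) we can identify $B_\ep$ with $M_2(F_\ep)$ so that $\Gamma$ fixes the standard vertex $x_0$ and $g\in F_\ep^\times a^{-\ell}T$. Then $\Delta_n$ fixes the vertices $a^ix_0$ for $0\le i\le n\ell$. For a finite interval $I\subset\Z$ put
\[
K_I=\bigcap_{i\in I}a^i\GL_2(\Oh)a^{-i}.
\]

Let $\hat B^\times$ be the group of finite ideles of $B$. Let $\tilde K$ be the inverse image of the group $\overline K$ of fact (i) in the ideles away from $\ep$. It is open, and compact modulo the centre. Hence it has arbitrarily small compact open normal subgroups. We fix a sufficiently small one, $K^\ep$, and consider the Shimura curves
\[
Y_I=B^\times\backslash\bigl((\C\setminus\R)\times\hat B^\times\bigr)/K^\ep K_I,
\qquad Y_j=Y_{[0,j]},\qquad Y_\infty=\varprojlim Y_I .
\]
They are surfaces and have canonical models over $F$. By strong approximation, the coverings between them induce bijections on connected components.

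Right multiplication by $a$ gives isomorphisms $Y_{I+1}\to Y_I$ and an automorphism $\theta$ of $Y_\infty$. Right multiplication also gives an action, commuting with $\theta$, of the finite group
\[
A=(\tilde K\times F_\ep^\times)\big/F^\times(K^\ep\times\Oh^\times).
\]

Let $\pi:Y_1\to Y_0$ be the natural map, and let $\pi':Y_1\to Y_0$ be the map induced by $\theta$. Both have degree $q+1$. Right multiplication by $a\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ is an automorphism $w$ of $Y_1$ with $\pi w=\pi'$. As one sees on the tree, $Y_j$ is the space of sequences $(y_1,\dots,y_j)$ in $Y_1$ with
\[
\pi'y_i=\pi y_{i+1}\quad\text{and}\quad y_{i+1}\ne wy_i .
\]
Likewise $Y_\infty$ is the space of two-sided sequences of this kind, and $\theta$ is the shift.

We use the following known description of the reduction. It is due to Carayol \cite{C} and Jarvis \cite[\S10]{J} for $F\ne\Q$, and to Buzzard \cite[Thm.~4.7]{Bu} for $F=\Q$.

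\begin{theorem}\label{model}
For sufficiently small $K^\ep$, the curve $Y_0$ has a proper smooth model $\Yh_0$ over $\Oh$, and $Y_1$ has a proper regular model $\Yh_1$, such that $\pi$ and $\pi'$ extend to finite morphisms with the following properties.

The special fibre of $\Yh_1$ is a reduced divisor $D^++D^-$, where $D^+$ and $D^-$ are smooth curves meeting transversally. The maps $\pi|D^+$ and $\pi'|D^-$ are isomorphisms onto the special fibre of $\Yh_0$. The maps $\pi'|D^+$ and $\pi|D^-$ are universal homeomorphisms of degree $q$ onto it. The set $D^+\cap D^-$ meets every component of $D^\pm$. It is the inverse image, under either $\pi$ or $\pi'$, of the finite set of supersingular points.
\end{theorem}

The complement of the supersingular points in the special fibre of $\Yh_0$ is called the ordinary locus. Both models are stable, so $A$ acts on them and $w$ acts on $\Yh_1$. Comparing inseparable degrees shows that $A$ preserves $D^+$ and $D^-$, while $w$ exchanges them.

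\begin{proof}[Proof of theorem \ref{main}]
{\it Step 1. A finite covering of $M$ maps to $Y_\infty$.}

A lift of $\gamma\in\Gamma$ to $B^\times$ can be written in $\hat B^\times$ as $\varepsilon\kappa$ with $\varepsilon\in\tilde K\times F_\ep^\times$ and $\kappa\in\GL_2(\Oh)$. The class $\psi(\gamma)$ of $\varepsilon$ defines a homomorphism $\psi:\Gamma\to A$. If $\gamma\in\Delta_n$, then $\kappa\in K_{[0,n\ell]}$. Similarly write $g=\varepsilon_ga^{-\ell}\kappa_g$ with $\kappa_g\in T$, and let $\psi(g)$ be the class of $\varepsilon_g$. For $\gamma\in\Delta$ we have $\psi(g\gamma g^{-1})=\psi(g)\psi(\gamma)\psi(g)^{-1}$.

Put $V_n=\Delta_n\backslash(\HH\times A)$, where $\Delta_n$ acts on $A$ through $\psi$. This is an $A$-torsor over $Z_n$. The formulas
\[
\sigma[z,b]=[z,b],\qquad\tau[z,b]=[gz,\psi(g)b]
\]
define a correspondence from $V_1$ to $V_0$ whose $n$-fold fibre product is $V_n$. Its path space $V$ is an $A$-torsor over $M$. We again write $\varphi$ for the shift of $V$.

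The formula $[z,b]\mapsto[z,b]$ defines $A$-equivariant holomorphic local isometries $V_n\to Y_{n\ell}$. They are compatible with $\sigma$. They take $\tau$ to $\theta^\ell$, because in $Y_{n\ell}$
\[
[gz,\varepsilon_gb]=[z,g^{-1}\varepsilon_gb]=[z,ba^\ell].
\]
In the limit we obtain an $A$-equivariant morphism $V\to Y_\infty$ which takes $\varphi$ to $\theta^\ell$.

\medskip
{\it Step 2. The morphism $V\to Y_\infty$ is finite \'etale.}

The area of $V_n$ is a constant times $d^n$. For $n\ge1$, the area of a component of $Y_{n\ell}$ is $(q+1)q^{n\ell-1}$ times that of a component of $Y_0$. Since $d=q^\ell$, the degrees of the maps $V_n\to Y_{n\ell}$ are bounded.

View $V_{2n}$ as the space of paths from time $-n$ to time $n$, mapping to $Y_{[-n\ell,n\ell]}$, and pull it back to $Y_\infty$. The image of $V$ in this finite \'etale $Y_\infty$-scheme is a union of connected components. The scheme $V$ is the inverse limit of these images, the transition maps are surjective, and the degrees are bounded. As $Y_\infty$ has finitely many components, the transition maps are eventually isomorphisms. This proves the claim.

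Finite \'etale coverings of $Y_\infty$, and morphisms between them, come from a finite level \cite[8.8.2, 17.7.8]{EGA}. After shifting that level by a power of $\varphi$, we obtain the following description. For some positive multiple $j$ of $\ell$, let
\[
\sigma,\tau:Y_{j+\ell}\longrightarrow Y_j
\]
forget the last, respectively the first, $\ell$ entries. There are a finite \'etale $W\to Y_j$ and an isomorphism $\sigma^*W\cong\tau^*W$, both $A$-equivariant, such that $(V,\varphi)$ is the path space of the resulting correspondence from $\sigma^*W$ to $W$.

\medskip
{\it Step 3. Two Frobenius correspondences.}

Identify $\C$ with $\overline F_\ep$ by a field isomorphism which is the identity on $F$. All the data above are then defined over a finite extension of $F_\ep$. Periodic points and their multipliers are algebraic notions, so they are not affected. Let $v$ be the valuation with $v(\varpi)=1$.

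Put $\Yh_1^+=\Yh_1\setminus D^-$. This scheme is smooth over $\Oh$, the map $\pi$ is \'etale on it, and $\pi$ identifies its special fibre with the ordinary locus. Form the $j$-fold fibre product of $\Yh_1^+$ over $\Yh_0$ by means of $\pi'$ and $\pi$, and remove the closed subsets $y_{i+1}=wy_i$. These do not meet the special fibre, since $w$ exchanges $D^+$ and $D^-$.

The resulting smooth scheme $\Yh_j^+$ has generic fibre $Y_j$. The map $\pi y_1$ identifies its special fibre with the ordinary locus. By theorem \ref{model}, the pair
\[
\sigma,\tau:\Yh^+_{j+\ell}\longrightarrow\Yh_j^+
\]
is a Frobenius correspondence of degree $q^\ell=d$. Starting from $\Yh_1^-=\Yh_1\setminus D^+$ we get a second one, with the roles of $\sigma$ and $\tau$ exchanged.

By proposition \ref{dwork}, after a finite extension of the base, $W$ extends to finite \'etale coverings $\Wh^\pm$ of $\Yh_j^\pm$. These carry Frobenius correspondences of degree $d$ and actions of $A$. Their special fibres are non-empty, since every geometric component of $Y_j$ has points reducing to the special fibre of $\Yh_j^\pm$. Let $\tilde C^\pm$ be the curves over $\F_d$ given by proposition \ref{periodic}.

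\medskip
{\it Step 4. Every periodic path is integral for exactly one of the two correspondences.}

A point $y\in Y_1(\overline F_\ep)$ extends to an $\overline\Oh$-point of $\Yh_1$. Let $v^\pm(y)\ge0$ be the valuation at $y$ of a local equation of $D^\pm$. These are the classical measures of supersingularity, cf.\ \cite{GK}. We have $v^+(y)+v^-(y)=1$, and $y$ extends to $\Yh_1^\pm$ if and only if $v^\mp(y)=0$.

Let $\omega$ be the relative dualizing sheaf of $\Yh_1$, and consider the map of line bundles
\[
d\pi:\pi^*\Omega^1_{\Yh_0/\Oh}\longrightarrow\omega .
\]
It is an isomorphism on $\Yh_1^+$, so its divisor is supported on $D^-$. Its restriction to $D^+$ is the inclusion $\Omega^1_{D^+}\subset\Omega^1_{D^+}(D^+\cap D^-)$. Every component of $D^-$ meets $D^+$ transversally, so the divisor of $d\pi$ is exactly $D^-$. In the same way the divisor of $d\pi'$ is $D^+$. Therefore the derivative $\delta(y)$ of $\pi'\pi^{-1}$ at $y$, computed in integral bases of the tangent spaces of $\Yh_0$, satisfies
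\begin{equation}\label{eq:delta}
v(\delta(y))=v^+(y)-v^-(y)\in[-1,1].
\end{equation}

Now let $x\in V$ be fixed by $\varphi^n$. Its image in $Y_\infty$ is a sequence $(y_i)$ with $y_{i+n\ell}=y_i$. The maps from $V$ to $M$ and to $Y_\infty$ are local isomorphisms on leaves. Hence the multiplier of the image of $x$ in $M$ is
\[
\lambda=\delta(y_1)\cdots\delta(y_{n\ell}).
\]
Theorem \ref{ideal} gives $v(\lambda+\lambda^{-1})=-n\ell$, so $v(\lambda)=\pm n\ell$. By \eqref{eq:delta}, either $v^-(y_i)=0$ for all $i$, or $v^+(y_i)=0$ for all $i$.

Since $\Wh^\pm$ is finite over $\Yh_j^\pm$, the point $x$ is thus an $\overline\Oh$-valued periodic path of exactly one of the two Frobenius correspondences. Conversely, every such path is a periodic point of $V$.

\medskip
{\it Step 5. Conclusion.}

Proposition \ref{periodic} now gives an $A$-equivariant bijection from the periodic points of $V$ onto $\tilde C^+(\overline\F_d)\amalg\tilde C^-(\overline\F_d)$. It takes $\varphi$ to Frobenius on the first set and to its inverse on the second. Put $C^\pm=\tilde C^\pm/A$. These are non-empty normal, hence smooth, affine curves over $\F_d$. The periodic points of $M$ are the $A$-orbits of the periodic points of $V$. Dividing by $A$ therefore gives the bijection in a).

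Put $C=C^+\amalg C^-$. Let $c_n$ be the number of geometric components of $C$ fixed by the $n$-th power of Frobenius, and let $\mu_i$ be the Frobenius eigenvalues on $H^1_c$. By Weil's theorem each $\mu_i$ is a root of unity or has absolute value $\sqrt d$. From \eqref{eq:lef} we get
\[
c_nd^n-\sum_i\mu_i^n=\#C(\F_{d^n})=2d^n-\Tr(U^n\mid H^1(X,\C)).
\]
By proposition \ref{lefschetz} the periodic sequence $c_n$ tends to $2$, so it is constant. Hence $C$ has exactly two geometric components, and $C^+$ and $C^-$ are geometrically irreducible. The remaining equality of power sums is b).

For c), put $V'=V\times_MM'$. This is finite \'etale over $Y_\infty$ and carries an action of $A\times G$. Increase $j$ by a multiple of $\ell$ so that the description in step 2 holds for $V'$ as well. This does not change $C^\pm$ or the bijection on closed orbits, since on the special fibres $\sigma$ is an isomorphism in the $+$ case and $\tau$ is one in the $-$ case.

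Steps 3 and 4 apply to $V'$ and give $G$-torsors $\tilde C'^\pm\to\tilde C^\pm$. Put $C'^\pm=\tilde C'^\pm/A$. Then $C'^\pm/G=C^\pm$. The geometric points of $C'^+\amalg C'^-$ are the periodic points of $M'$, compatibly with $G$ and with $\varphi'$ as in a). Since $G$ acts freely on $M'$, the maps $C'^\pm\to C^\pm$ are \'etale $G$-coverings, and the assertion on monodromy follows.
\end{proof}

\noindent{\bf Remarks} 1) In \cite{D2} the flow multiplies the leafwise metric by $e^t$, so the multiplier of $\gamma_x$ has squared complex absolute value $Nx$. Here all multipliers have complex absolute value one. Step 4 shows that the expansion has moved to a finite place: for the normalized absolute value of $F_\ep$, the multiplier of $\gamma_x$ has absolute value $Nx^{\mp1}$ for $x\in C^\pm$.

2) The operator $\varphi^*$ is unitary on leafwise forms which are square integrable for the natural invariant measure of $M$. For $n\geq0$, the compression of $\varphi^{n*}$ to the harmonic forms pulled back from $X$ is $d^{-n}U^n$. So the zeroes in corollary \ref{rh}, shifted by one, appear as resonances of the flow.

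\section{Examples of large genus}

\begin{theorem}
For every prime power $q$ there are systems $(M,\varphi)$ of degree $q$ which satisfy the assumptions of theorem \ref{main} and for which the genus of $C^+$ and $C^-$ is arbitrarily large.
\end{theorem}

\begin{proof}
Write $q=p^f$. Choose a totally real field $F$ of degree $f$ in which $\ep=(p)$ is prime. Choose a quaternion division algebra $B$ over $F$ which is split at $\ep$ and at exactly one real place, and a maximal order $\Oh_B$.

By the norm theorem of Hasse and Schilling, $B$ contains an element of reduced norm $p$. By strong approximation we can multiply it by an element of norm one to obtain $g\in\Oh_B$ with $\nrd g=p$ and $\trd g\notin\ep$. Thus $\ell_\ep(g)=1$, and $g$ is a unit of $\Oh_B$ at all other primes.

Identify $B_\ep$ with $M_2(F_\ep)$ so that $g\in F_\ep^\times a^{-1}T$. Let $\tilde K$ be generated by the centre and the unit group of $\hat\Oh_B$ away from $\ep$, and let $K^\ep$ be a small open normal subgroup of that unit group. Let $\Delta_n$ be the image of $B_+^\times\cap K^\ep K_{[0,n+1]}$ in $\PSL_2(\R)$, and put $\Gamma=\Delta_0$ and $\Delta=\Delta_1$. Then
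\[
g\Delta g^{-1}\subset\Gamma,\qquad\Delta_n=\bigcap_{0\le i<n}g^{-i}\Delta g^i\quad(n\ge1).
\]
By strong approximation $[\Gamma:\Delta_n]=q^n$. So we have an irreducible correspondence of degree $q$, and its ideal is $\ep$.

The homomorphism $\psi$ of section 5 is trivial on $\Gamma$. Hence $V=M\times A$, and each copy of $M$ maps isomorphically onto a component of $Y_\infty$. It follows that $C^+$ and $C^-$ become isomorphic over $\overline\F_q$ to the ordinary locus of a geometric component of the special fibre of $\Yh_0$. Their genus is that of a component of $Y_0$, and this tends to infinity as $K^\ep$ shrinks.
\end{proof}

Some hypothesis on $\ea$ is needed in theorem \ref{main}. Take $F=\Q$ and $B$ split at $2$ and $3$, and carry out the same construction at both primes, with $g$ of reduced norm $6$ and trace prime to $6$. This gives a system with $d=6$ and $\ea=(6)$. By \eqref{eq:lef} the number of fixed points of $\varphi^n$ is asymptotic to $2\cdot6^n$. No curve over a finite field has this growth of points.

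\end{document}
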